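\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\sg}{\mathfrak{s}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}

\DeclareMathOperator{\SPAN}{span}
\DeclareMathOperator{\sech}{sech}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\title[Internal modes and asymptotic stability for the Zakharov system]
{Non-existence of internal mode and asymptotic stability for all solitary waves of the 1D Zakharov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no solitary wave of the one-dimensional Zakharov system, whatever its size and speed, has an internal mode or a threshold resonance. Martel and Rialland had obtained this for small solitary waves. The proof counts the real zeros of the Fourier transform of a possible mode. We then deduce that every solitary wave is locally asymptotically stable in the energy space.
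\end{abstract}

\maketitle

\section{Introduction and main results}

The scalar Zakharov system on the line,
\begin{equation}\label{ZL}
\left\{ \begin{aligned}i\partial_t u &= - \partial_x^2 u - nu \\
\partial_t n &= - \partial_x v \\
\partial_t v &= - \partial_x n + \partial_x (|u|^2 )
\end{aligned}\right.
\end{equation}
models the interaction of a Langmuir wave, with complex envelope $u(t,x)$, and an ion sound wave, described by the real functions $n(t,x)$ and $v(t,x)$; see \cite{Za}. Every initial datum in the energy space
\[
\mathcal X=H^1(\R;\C)\times L^2(\R;\R)\times L^2(\R;\R)
\]
generates a global solution in $C^0(\R,\mathcal X)$ \cite{BC,GTV}, along which the mass, the energy and the momentum
\[
\int |u|^2,\qquad
\int \Big( | \partial_x u |^2 - n |u|^2 + \frac{n^2+v^2}{2} \Big),\qquad
\int \big(\Im (\overline{u}\, \partial_x u) + nv\big)
\]
are constant. The flow commutes with translations and with phase rotations of $u$. At small amplitude, $n$ is formally close to $|u|^2$, and the system reduces to the cubic Schr\"odinger equation
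\begin{equation}\label{nls}
i \partial_t u + \partial_x^2 u + |u|^2u =0.
\end{equation}

Let $Q(y)=\sqrt2\sech y$ and $\phi_\omega(y)=\sqrt\omega\, Q(\sqrt\omega\, y)$. For $\omega>0$ and $\beta\in(-1,1)$, the profile
\[
\mathbf S_{\omega,\beta}(y)=\Big(\sqrt{1-\beta^2}\,\phi_\omega(y)e^{i\beta y/2},\ \phi_\omega^2(y),\ \beta\phi_\omega^2(y)\Big)
\]
generates a solitary wave of \eqref{ZL}, which travels with speed $\beta$ and whose phase rotates with frequency $\omega+\beta^2/4$. These waves are orbitally stable \cite{Oh,Wu}: for any $\eta>0$ there is $\delta>0$ such that $\|(u,n,v)(0)-\mathbf S_{\omega,\beta}\|_{\mathcal X}\leqslant\delta$ implies
\begin{equation}\label{orb}
\sup_{t\geqslant0}\ \inf_{\gamma,\sigma\in\R}\big\|(e^{-i\gamma}u,n,v)(t,\cdot+\sigma)-\mathbf S_{\omega,\beta}\big\|_{\mathcal X}\leqslant\eta .
\end{equation}

Asymptotic stability depends on finer spectral information; see the review \cite{Ge}. The solitons of \eqref{nls} have a threshold resonance, and they are not asymptotically stable in the energy space. A semilinear perturbation of \eqref{nls} may remove the resonance \cite{Ma1,Ri1} or turn it into an internal mode \cite{CM,Ma2}, that is, into a non-trivial periodic solution of the linearised flow. Local asymptotic stability has been proved in both situations in the articles just quoted. For the Zakharov system, local decay of small solutions was studied in \cite{Mar} and multi-solitary waves were constructed in \cite{Ri2}. The work closest to ours is that of Martel and Rialland \cite{MR}. They proved that, for fixed $\beta$ and for $\omega$ small enough, there is neither an internal mode nor a resonance, and they proposed this as a first step towards asymptotic stability. Their proof is a perturbation argument around \eqref{nls}. Here we remove the smallness assumption, and we prove asymptotic stability in the whole range of parameters.

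We use the linearisation of \cite{MR}. In the variables $s=\omega t$ and $y=\sqrt\omega(x-\beta t)$, write
\begin{gather*}
u=\sqrt{\omega(1-\beta^2)}\,(Q+U_1+iU_2)\,e^{i(\omega t-\beta^2t/4+\beta x/2)},\\
n=\omega(Q^2+2QU_1+N),\qquad v=\omega(\beta Q^2+2\beta QU_1+V).
\end{gather*}
With $L_+=-\partial_y^2+1-3Q^2$ and $L_-=-\partial_y^2+1-Q^2$, the first order terms satisfy
\begin{equation}\label{LinZ}
\left\{ \begin{aligned} \partial_s U_1 &= L_- U_2 \\
\partial_s U_2 &= - L_+ U_1 +QN \\
\sqrt{\omega}\, \partial_s( N+2 Q U_1) &= \partial_y(\beta N - V) \\
\sqrt{\omega}\,\partial_s (V+2\beta Q U_1)&= \partial_y(\beta V-N).
\end{aligned} \right.
\end{equation}
Our first result extends \cite[Theorem 1]{MR} to all solitary waves.

\begin{theorem}\label{thmPer}
For every $\omega>0$ and every $\beta\in(-1,1)$, the time-periodic solutions of \eqref{LinZ} in $C^0(\R,H^1(\R)^2\times L^2(\R)^2)$ are exactly the stationary solutions $(a_1Q',a_2Q,0,0)$, where $a_1,a_2\in\R$.
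\end{theorem}

It suffices to treat one time frequency at a time (see the Appendix). A complex mode $e^{i\lambda s}(f_1,f_2,f_N,f_V)(y)$ solves \eqref{LinZ} when
\begin{equation}\label{IM}
\left\{ \begin{aligned}
L_- f_2 &= i\lambda f_1\\
L_+ f_1 &= -i\lambda f_2+Qf_N\\
\beta f_N'-f_V'&=i\varepsilon(f_N+2Qf_1)\\
\beta f_V'-f_N'&=i\varepsilon(f_V+2\beta Qf_1)
\end{aligned} \right.
\qquad\text{where }\varepsilon=\lambda\sqrt\omega .
\end{equation}
We solve this system in a class where $f_1$ and $f_2$ need not decay.

\begin{theorem}\label{thmIM}
Let $\omega>0$, $\beta\in(-1,1)$ and $\lambda\in\R$. Let $(f_1,f_2,f_N,f_V)$ be a complex-valued solution of \eqref{IM} such that
\begin{equation}\label{class}
f_1',\ f_2',\ f_N,\ f_V\in L^2(\R).
\end{equation}
If $\lambda\neq0$, then $f_1=f_2=f_N=f_V=0$. If $\lambda=0$, then $f_1\in\C Q'$, $f_2\in\C Q$ and $f_N=f_V=0$.
\end{theorem}

In particular, there is no resonance at $\lambda=\pm1$ in the sense of \cite[Remark 2]{MR}, that is, no non-zero bounded solution with derivative in $L^2$. Indeed, such a solution satisfies \eqref{class} by the last two lines of \eqref{IM}. The class \eqref{class} is also exactly what we need for the nonlinear problem.

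\begin{theorem}\label{thmAS}
Let $\omega_0>0$ and $\beta_0\in(-1,1)$. For every $\alpha>0$ there exists $\delta>0$ with the following property. If $(u,n,v)$ is a solution of \eqref{ZL} such that
\[
\|(u,n,v)(0)-\mathbf S_{\omega_0,\beta_0}\|_{\mathcal X}\leqslant\delta,
\]
then there exist $\omega_+>0$ and $\beta_+\in(-1,1)$ with $|\omega_+-\omega_0|+|\beta_+-\beta_0|\leqslant\alpha$, and $C^1$ functions $\gamma,\sigma:[0,+\infty)\to\R$, such that, as $t\to+\infty$,
\[
(e^{-i\gamma(t)}u,n,v)(t,\cdot+\sigma(t))\longrightarrow\mathbf S_{\omega_+,\beta_+}
\quad\text{in }L^\infty_{\rm loc}\times L^2_{\rm loc}\times L^2_{\rm loc},
\]
$\dot\sigma(t)\to\beta_+$ and $\dot\gamma(t)\to\omega_++\beta_+^2/4$.
\end{theorem}

\begin{remark}
No symmetry or decay is assumed on the perturbation. The notion of local asymptotic stability is that of \cite{Ma1}. The proof also shows that the local energy norm of the perturbation, including the derivative of its Schr\"odinger component, is square integrable in time; see \eqref{final}. We do not prove that $\partial_xu$ converges strongly in $L^2_{\rm loc}$, and we obtain no rate of convergence. To our knowledge, Theorem \ref{thmAS} is new even for small $\omega_0$.
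\end{remark}

\begin{remark}
The proof of Theorem \ref{thmIM} takes place in the spatial Fourier variable. A localised mode emits no sound, and this forces a certain Fourier transform to vanish at the two acoustic wave numbers. The other operations in the system are multiplications by polynomials and convolutions with $\widehat Q$, and the latter cannot create zeros. Going once around the system, we find that the number $k$ of real zeros satisfies $k\leqslant k-2$. In the limit \eqref{nls}, the two forced zeros disappear, which is consistent with the resonance of that equation.

The variation diminishing property used here is classical \cite{Ka}. Total positivity in the Fourier variable was applied to solitary waves by Albert \cite{Al}, to study the lowest eigenvalues of self-adjoint linearised operators; see also \cite{AL}. For Schr\"odinger equations, embedded eigenvalues are excluded by sign arguments in the space variable in \cite{CGP,Kim}.
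\end{remark}

\begin{remark}
The proof of Theorem \ref{thmAS} starts with a large scale virial estimate of the type introduced in \cite{KMM,Ma1}, which leaves a localised error term. Cuccagna and Maeda \cite{CM} control such terms by Kato smoothing; see \cite{BCDM} for a recent application to a Boussinesq system. We follow this general strategy, but we replace the smoothing estimates by an inequality at fixed time frequency (Lemma \ref{lemC}). It follows from Theorem \ref{thmIM} by compactness, in the manner of the classical proofs of the limiting absorption principle.
\end{remark}

\subsection*{Notation}
We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $\langle f,g\rangle=\int f\cdot g$, without complex conjugation, also when $f$ is a distribution. The Fourier transform is $\widehat f(\xi)=\int e^{-i\xi y}f(y)\,dy$. We denote by $\cY$ the space of smooth functions $f$ for which there is $\theta>0$ such that $f^{(k)}(y)=O(e^{-\theta|y|})$ for all $k\geqslant0$. If $f\in\cY$, then $\widehat f$ is an analytic Schwartz function on $\R$. For an analytic function $F:\R\to\R$ which is not identically zero, $\zz(F)$ is the number of its real zeros counted with multiplicity, and $\sg(F)\leqslant\zz(F)$ is the number of its sign changes, that is, of its real zeros of odd multiplicity. Both numbers may be infinite.

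\section{Basic spectral properties}

We have $L_+Q'=0$ and $L_-Q=0$. Since Wronskians are constant, any solution of $L_+f=0$ or $L_-f=0$ which is not a multiple of $Q'$, respectively $Q$, grows exponentially. Set
\[
S=\partial_y+\tanh y,\qquad S^*=-\partial_y+\tanh y,\qquad M=-\partial_y^2+1 .
\]
We use the standard Darboux identities (see \cite{CGNT,Ma1})
\begin{equation}\label{facto}
S^*S=L_-,\qquad SS^*=M,\qquad S(Qf)=Qf',\qquad QS^*f=-(Qf)' .
\end{equation}

The next lemma expresses the total positivity of the kernel $\sech(\xi-\eta)$; see \cite{Ka}. We give the proof, since the second part, which is needed for resonances, involves a singular Fourier transform.

\begin{lemma}\label{lemTP}
Let $f$ be a bounded function such that the distribution $\widehat f$ is real.
\begin{enumerate}
\item[(i)] If $f\in\cY$ and $f\not\equiv0$, then $\zz(\widehat{Qf})\leqslant\sg(\widehat f\,)$.
\item[(ii)] If $f'\in\cY$ and $f'\not\equiv0$, then $\zz(\widehat{Qf})\leqslant\sg(\xi\widehat f\,)+1$.
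\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $Qf\in\cY$. Set $X=e^{\pi\xi}$ and $Y=e^{\pi\eta}$. Since $\widehat Q(\xi)=\sqrt2\,\pi\sech(\pi\xi/2)$, we have
\[
\widehat{Qf}(\xi)=\frac1{2\pi}(\widehat Q*\widehat f\,)(\xi)=\sqrt{2X}\,\Big\langle\widehat f(\eta),\frac{\sqrt Y}{X+Y}\Big\rangle ,
\]
where the test function is a Schwartz function of $\eta$, depending smoothly on $X>0$. Take $k\geqslant1$ zeros $\xi_1,\dots,\xi_k$ of $\widehat{Qf}$, each one repeated at most as many times as its multiplicity, and let $X_j=e^{\pi\xi_j}$. Differentiating in $X$, we see that $\widehat f$ annihilates $\sqrt Y(X_j+Y)^{-l}$ for $1\leqslant l\leqslant$ the multiplicity of $\xi_j$. By partial fractions,
\begin{equation}\label{annih}
\langle\widehat f,\varphi_P\rangle=0,\qquad\text{where }\varphi_P(\eta)=\frac{\sqrt Y\,P(Y)}{(X_1+Y)\cdots(X_k+Y)},
\end{equation}
for every polynomial $P$ of degree at most $k-1$.

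In case (i), suppose that $\sg(\widehat f\,)\leqslant k-1$. Let $P(Y)$ be the product of the factors $Y-e^{\pi\eta_j}$ over the sign changes $\eta_j$ of $\widehat f$. Then $\widehat f\varphi_P$ has a constant sign and is not identically zero, which contradicts \eqref{annih}.

In case (ii), $\psi=\xi\widehat f=-i\widehat{f'}$ is a non-zero real analytic Schwartz function. Suppose that $\sg(\psi)\leqslant k-2$. Let $P(Y)$ be the product of $Y-1$ and of the factors $Y-e^{\pi\eta_j}$ over the sign changes of $\psi$. Then $\varphi_P/\eta$ is a Schwartz function and $\langle\widehat f,\varphi_P\rangle=\int\psi\varphi_P/\eta\,d\eta$. As $(Y-1)/\eta>0$, the integrand has a constant sign and is not identically zero. This contradicts \eqref{annih} again.
\end{proof}

\section{Proof of non-existence of internal mode}

This section contains the proof of Theorem \ref{thmIM}. We fix a solution of \eqref{IM} satisfying \eqref{class}. Since $\beta^2\neq1$, \eqref{IM} is a regular linear system of ordinary differential equations, and the solution is smooth. Moreover,
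\begin{equation}\label{growth}
|f_1(y)|+|f_2(y)|=O(1+|y|^{1/2}).
\end{equation}

\subsection{The eigenvalue zero case}
If $\lambda=0$, then $f_N$ and $f_V$ are constant, hence zero. Thus $L_+f_1=L_-f_2=0$, and \eqref{growth} gives $f_1\in\C Q'$ and $f_2\in\C Q$.

In the rest of the section, $\lambda\neq0$. We set
\[
a=\frac{\varepsilon}{1+\beta},\qquad b=\frac{\varepsilon}{1-\beta},\qquad \widetilde f_N=f_N+2Qf_1 .
\]
The acoustic wave numbers $a$ and $-b$ are distinct and non-zero.

\subsection{Behaviour at infinity}
The sum and the difference of the last two lines of \eqref{IM} are
\begin{equation}\label{sound}
\begin{aligned}
(\partial_y+ib)(f_N+f_V)&=-2ib(1+\beta)Qf_1,\\
(\partial_y-ia)(f_N-f_V)&=2ia(1-\beta)Qf_1 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lemD}
The functions $f_N,f_V,f_1',f_2'$ belong to $\cY$. If $|\lambda|\neq1$, then also $f_1,f_2\in\cY$.
\end{lemma}

\begin{proof}
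By \eqref{growth} and \eqref{sound}, the derivatives of $e^{iby}(f_N+f_V)$ and of $e^{-iay}(f_N-f_V)$ are $O(e^{-|y|/2})$. These two functions are in $L^2$, so their limits at $\pm\infty$ are zero, and $|f_N|+|f_V|=O(e^{-|y|/2})$. By the first two lines of \eqref{IM}, the functions $f_\pm=f_1\pm if_2$ satisfy
\[
-f_\pm''+(1\pm\lambda)f_\pm=Q^2f_\pm+Q\widetilde f_N=O(e^{-|y|}).
\]
By variation of constants, on each half-line, $f_\pm$ is the sum of a solution of the homogeneous equation and of a function which decays exponentially together with its derivative. Since $f_\pm'\in L^2$, the homogeneous part is a decaying exponential (possibly zero) if $1\pm\lambda\neq0$, and a constant if $1\pm\lambda=0$. The higher derivatives are estimated by differentiating the equations.
\end{proof}

\subsection{The transformed problem}
Define
\[
W=\frac1{i\lambda}Sf_2,\qquad G=\widetilde f_N{}',\qquad H=QW .
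\]
By Lemma \ref{lemD},
\begin{equation}\label{classW}
W',\,G,\,H\in\cY,\qquad\text{and}\qquad W\in\cY\ \text{ if }|\lambda|\neq1 .
\end{equation}
By \eqref{facto}, the first line of \eqref{IM} gives $f_1=S^*W$, and so $Sf_1=MW$ and $Qf_1=-H'$. The second line reads $L_-f_1=-i\lambda f_2+Q\widetilde f_N$. Applying $S$, we obtain
\begin{equation}\label{T1}
(M^2-\lambda^2)W=QG .
\end{equation}
Next, since $a(1-\beta)-b(1+\beta)=2(a-b)$, the equations \eqref{sound} give
\[
(\partial_y-ia)(\partial_y+ib)f_N=\big(2i(a-b)\partial_y-2ab\big)(Qf_1).
\]
Equivalently, $(\partial_y-ia)(\partial_y+ib)\widetilde f_N=2(Qf_1)''$. Differentiating once more,
\begin{equation}\label{T2}
(\partial_y-ia)(\partial_y+ib)G=-2H'''' .
\end{equation}
Eliminating $W$ and $G$, we also get a scalar equation of order six,
\begin{equation}\label{ODE}
(\partial_y-ia)(\partial_y+ib)\big[\cosh y\,(M^2-\lambda^2)(\cosh y\,H)\big]+4H''''=0 .
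\end{equation}

\subsection{Finiteness of the number of zeros}
The behaviour of $\widehat H$ at infinity is governed by the complex singularities of $H$. The point of the next proof is that the exponents at these singularities are real, so that $\widehat H$ does not oscillate.

\begin{lemma}\label{lemF}
If $H\in\cY$ is a non-zero solution of \eqref{ODE}, then $\widehat H$ has finitely many real zeros.
\end{lemma}

\begin{proof}
Since $\widehat H$ is analytic, it is enough to show that $\widehat H(\xi)\neq0$ for $|\xi|$ large. Changing $y$ into $-y$ exchanges $a$ and $b$, so we only consider $\xi\to+\infty$.

\emph{Step 1: complex continuation.}
The coefficients of \eqref{ODE} are linear combinations of $1$, $e^{2y}$ and $e^{-2y}$. The coefficient of $H^{(6)}$ is $\cosh^2y$, and that of $H^{(5)}$ is $\cosh y\,(8\sinh y-i(a-b)\cosh y)$. Hence $H$ extends holomorphically to the simply connected domain $\C\setminus\{it:t\in\R,\ |t|\geqslant\pi/2\}$. After division by $\cosh^2y$, the coefficients are bounded on $\{|\Re y|\geqslant1\}$. By Gronwall's inequality on vertical segments, $H$ decays exponentially as $|\Re y|\to+\infty$, uniformly for $\Im y$ bounded. This justifies the changes of contour below.

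Let $t_0\geqslant\pi/2$ be the supremum of the numbers $t$ such that $H$ extends holomorphically to the strip $-t<\Im y<\pi/2$. Suppose that $t_0=+\infty$. Since the coefficients are $i\pi$-periodic, the seven functions $H(\cdot-ij\pi)$, $0\leqslant j\leqslant6$, solve \eqref{ODE} on $\R$. Their Fourier transforms are $e^{j\pi\xi}\widehat H(\xi)$, so they are linearly independent. This is impossible for an equation of order six. Thus $t_0$ is finite, $y_0=-it_0$ is a zero of $\cosh$, and $H$ does not extend holomorphically to a neighbourhood of $y_0$.

\emph{Step 2: the singularity at $y_0$.}
The form of the two leading coefficients shows that $y_0$ is a regular singular point. Near $y_0$, we have $\cosh y\sim\pm i(y-y_0)$. Inserting $(y-y_0)^\nu$ into \eqref{ODE}, we find the indicial polynomial
\begin{multline*}
-(\nu+1)\nu(\nu-1)(\nu-2)^2(\nu-3)+4\nu(\nu-1)(\nu-2)(\nu-3)\\
=-(\nu+2)\nu(\nu-1)(\nu-2)(\nu-3)^2 .
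\end{multline*}
Its roots are integers, not less than $-2$. By the Fuchs--Frobenius theorem \cite[Chapter 4]{CL}, for $|z|<\pi$ and $z\notin(-\pi,0]$ there is a convergent expansion
\[
H(y_0+iz)=\sum_{l=0}^5\sum_{j\geqslant-2}c_{j,l}\,z^j(\log z)^l .
\]
Call a pair $(j,l)$ singular if $j<0$ or $l\geqslant1$. By Step 1, $c_{j,l}\neq0$ for some singular pair. Let $j_0$ be the smallest $j$ for which this occurs.

\emph{Step 3: asymptotics.}
In the integral defining $\widehat H(\xi)$, we push the contour down to $\Im y=-t_0-1$, going around the vertical cut below $y_0$. In the variable $z$, this gives, as $\xi\to+\infty$,
\[
\frac{e^{t_0\xi}}{2\pi}\widehat H(\xi)=\frac1{2\pi i}\int_{\mathcal C}e^{\xi z}H(y_0+iz)\,dz+O(e^{-\xi}).
\]
Here $\mathcal C$ runs from $-1$ to $-1/\xi$ along the lower side of the cut, follows the circle $|z|=1/\xi$ counterclockwise, and returns to $-1$ along the upper side. Hankel's formula for $1/\Gamma$, differentiated with respect to the exponent, gives
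\begin{align*}
\frac1{2\pi i}\int_{\mathcal C}e^{\xi z}z^j(\log z)^l\,dz
&=\partial_\nu^l\Big(\frac{\xi^{-\nu-1}}{\Gamma(-\nu)}\Big)\Big|_{\nu=j}+O(e^{-\xi/2})\\
&=\xi^{-j-1}P_{j,l}(\log\xi)+O(e^{-\xi/2}),
\end{align*}
where $P_{j,l}$ is a polynomial. The zeros of $1/\Gamma(-\nu)$ are the non-negative integers, and they are simple. Therefore $P_{j,l}=0$ if $(j,l)$ is not singular. For a singular pair, $P_{j,l}$ has degree exactly $l$ if $j<0$, and exactly $l-1$ if $j\geqslant0$. In particular, the polynomial $P=\sum_lc_{j_0,l}P_{j_0,l}$ is not zero. The sum of the terms with $j>j_0$ is $O(|z|^{j_0+1/2})$ on $\mathcal C$, and contributes $O(\xi^{-j_0-3/2})$ to the integral. Hence
\[
\widehat H(\xi)=2\pi e^{-t_0\xi}\,\xi^{-j_0-1}\big(P(\log\xi)+O(\xi^{-1/2})\big),
\]
which does not vanish for $\xi$ large.
\end{proof}

\subsection{Counting the zeros}

\begin{proposition}\label{propW}
If $W$, $G$ and $H=QW$ satisfy \eqref{classW}, \eqref{T1} and \eqref{T2}, then $W=0$.
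\end{proposition}

\begin{proof}
Suppose that $W\not\equiv0$. The involution $f^\sharp(y)=\overline{f(-y)}$, which is complex conjugation on the Fourier side, preserves \eqref{classW}--\eqref{T2}. Replacing $(W,G)$ by $(W+W^\sharp,G+G^\sharp)$ or by $i(W-W^\sharp,G-G^\sharp)$, we may assume that $\widehat W$ and $\widehat G$ are real, and still $W\not\equiv0$. Then $\widehat H$ is real. By Lemma \ref{lemF},
\[
k=\zz(\widehat H)<+\infty .
\]
The Fourier transforms of \eqref{T1} and \eqref{T2} are
\begin{align}
\big((\xi^2+1)^2-\lambda^2\big)\widehat W&=\widehat{QG},\label{F1}\\
(\xi-a)(\xi+b)\widehat G&=2\xi^4\widehat H.\label{F2}
\end{align}
By \eqref{F2}, $G\not\equiv0$ and $\widehat H$ vanishes at the two distinct non-zero points $a$ and $-b$. Thus $\widehat G=\xi^4F$, where $F=2\widehat H/((\xi-a)(\xi+b))$ is analytic and $\zz(F)=k-2$. By Lemma \ref{lemTP}(i),
\begin{equation}\label{upper}
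\zz(\widehat{QG})\leqslant\sg(\widehat G)=\sg(F)\leqslant k-2 .
\end{equation}

If $|\lambda|\neq1$, then $W\in\cY$, and Lemma \ref{lemTP}(i) and \eqref{F1} give
\[
k=\zz(\widehat{QW})\leqslant\sg(\widehat W)\leqslant\zz(\widehat W)\leqslant\zz(\widehat{QG}).
\]
If $|\lambda|=1$, then \eqref{F1} reads $\widehat{QG}=\xi(\xi^2+2)\psi$, where $\psi=\xi\widehat W=-i\widehat{W'}$ is analytic. In particular $W'\not\equiv0$, and Lemma \ref{lemTP}(ii) gives
\[
k\leqslant\sg(\psi)+1\leqslant\zz(\psi)+1=\zz(\widehat{QG}).
\]
In both cases, \eqref{upper} yields $k\leqslant k-2$, a contradiction.
\end{proof}

It follows that $f_1=S^*W=0$. By \eqref{sound}, $|f_N\pm f_V|$ are constant, and so $f_N=f_V=0$. The second line of \eqref{IM} then gives $f_2=0$. This proves Theorem \ref{thmIM}.

\section{Proof of asymptotic stability}

Fix $p_0=(\omega_0,\beta_0)$ and a solution of \eqref{ZL} satisfying \eqref{orb} for $\mathbf S_{\omega_0,\beta_0}$, where $\eta>0$ will be chosen small. In this section we do not rescale the variables. The constants $C$, and those implied by $\lesssim$, depend only on $p_0$. In particular, they do not depend on $\eta$, on time, or on the parameters $A$, $\mu$ and $T$ introduced below.

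\subsection{The linearised operator}
For $p=(\omega,\beta)$ close to $p_0$, set
\[
q=\sqrt{1-\beta^2}\,\phi_\omega,\qquad r=\phi_\omega^2,\qquad L=-\partial_y^2+\omega-r,
\]
so that $Lq=0$ and $q^2=(1-\beta^2)r$. For $\bw=(w_1,w_2,w_3,w_4)$, define
\[
\cL\bw=\big(Lw_2,\ -Lw_1+qw_3,\ \partial_y(\beta w_3-w_4),\ \partial_y(\beta w_4-w_3+2qw_1)\big).
\]
The system \eqref{LinZ} becomes $\partial_t\bw=\cL\bw$ under the substitution
\[
\bw(t,y)=\Big(\sqrt{\omega(1-\beta^2)}\,(U_1,U_2),\ \omega(N+2QU_1),\ \omega(V+2\beta QU_1)\Big)(\omega t,\sqrt\omega\,y).
\]
We introduce the vectors
\begin{align*}
T_1&=(0,-q,0,0),& T_2&=(q',0,r',\beta r'),\\
\Theta_1&=(\partial_\omega q,0,\partial_\omega r,\beta\partial_\omega r),& \Theta_2&=(\partial_\beta q,\tfrac12yq,0,r),\\
Z_1&=(q,0,0,0),& Z_2&=(0,-2q',\beta r,r).
\end{align*}
The vectors $Z_1$ and $Z_2$ come from the mass and the momentum. From $Lq'=r'q$, $L\partial_\omega q=q\partial_\omega r-q$ and $L(yq)=-2q'$, one checks that for $j,k\in\{1,2\}$,
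\begin{equation}\label{alg}
\cL T_j=0,\qquad\cL\Theta_j=-T_j,\qquad\cL^*Z_j=0,\qquad\langle T_k,Z_j\rangle=0 .
\end{equation}
Since $\int r=4\omega^{1/2}$ and $\int r^2=\frac{16}3\omega^{3/2}$, we also have
\begin{equation}\label{mat}
\big(\langle\Theta_k,Z_j\rangle\big)_{j,k}=
\begin{pmatrix}(1-\beta^2)\omega^{-1/2}&-4\beta\omega^{1/2}\\
8\beta\omega^{1/2}&2(1-\beta^2)\omega^{1/2}+\frac{16}3\omega^{3/2}\end{pmatrix},
\end{equation}
and this matrix has a positive determinant. A superscript $0$ indicates that $p=p_0$. Let
\[
Y_1=(0,-q^0,0,0),\qquad Y_2=(\partial_yq^0,0,0,0).
\]
For $p$ close to $p_0$, the matrix $(\langle T_k,Y_j\rangle)_{j,k}$ is diagonal and invertible. Theorem~\ref{thmIM} can now be restated as follows.
\begin{equation}\label{liou}
\begin{gathered}
\text{If }\lambda\in\R,\ \ \cL^0\bff=i\lambda\bff\ \text{ and }\ f_1',f_2',f_3,f_4\in L^2,\\
\text{then }\bff\in\SPAN_\C(T_1^0,T_2^0),\text{ and }\bff=0\text{ if }\lambda\neq0 .
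\end{gathered}
\end{equation}

Finally, let $\kappa=\sqrt{\omega_0}/4$ and $\rho(y)=\sech(\kappa y)$. The functions $q$, $r$, the vectors above, and their derivatives of any fixed order in $y$ and $p$, are $O(\rho^3)$, uniformly for $p$ close to $p_0$. For real or complex vectors $\bw$, we set
\[
|\bw|_\rho^2=\|\rho w_1\|^2+\|\rho w_2\|^2 .
\]

\subsection{Modulation}
For $\eta$ small, there are $C^1$ functions $\gamma$, $\sigma$ and $p=(\omega,\beta)$ on $[0,+\infty)$ such that, with $y=x-\sigma(t)$ and $w=w_1+iw_2$,
\begin{equation}\label{dec}
u=e^{i\gamma+i\beta y/2}(q+w),\qquad n=r+w_3,\qquad v=\beta r+w_4,
\end{equation}
where the real vector $\bw(t,y)$ satisfies
\begin{gather}
\langle\bw,Y_j\rangle=\langle\bw,Z_j\rangle=0\qquad(j=1,2),\label{orth}\\
\|w\|_{H^1}+\|w_3\|+\|w_4\|+|p-p_0|\lesssim\eta .\label{small}
\end{gather}
Here $q$, $r$ and $Z_j$ are evaluated at $p(t)$. This is the usual application of the implicit function theorem. At the solitary wave, the derivatives of $\bw$ with respect to $\gamma,\sigma,\omega,\beta$ are $T_1$, $T_2-\frac\beta2T_1$, $-\Theta_1$, $-\Theta_2$. By \eqref{alg} and \eqref{mat}, the Jacobian matrix of the four conditions \eqref{orth} is block triangular and invertible. The parameters are $C^1$ because the solution is $C^1$ in time with values in $H^{-1}$, and \eqref{orth} tests it against Schwartz functions.

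Set
\[
m_1=\dot\gamma-\omega-\tfrac12\beta\dot\sigma+\tfrac14\beta^2,\qquad m_2=\dot\sigma-\beta,\qquad\ell=\|\rho\bw\| .
\]
Inserting \eqref{dec} into \eqref{ZL}, we find
\begin{equation}\label{eqw}
\partial_t\bw=\cL\bw+K+\mathcal N,
\end{equation}
where
\begin{align*}
K&=m_1T_1+m_2T_2-\dot\omega\Theta_1-\dot\beta\Theta_2,\\
\mathcal N&=m_2\partial_y\bw+\big(w_3-m_1-\tfrac12\dot\beta y\big)(-w_2,w_1,0,0)+\big(0,0,0,\partial_y|w|^2\big).
\end{align*}

\begin{lemma}\label{lemM}
For $\eta$ small, $|m_1|\lesssim\ell$, $|m_2|\lesssim|\bw|_\rho+\ell^2$ and $|\dot p|\lesssim\ell^2$.
\end{lemma}

\begin{proof}
Differentiating \eqref{orth} and using $\cL^*Z_j=0$, we get
\[
\langle K,Y_j\rangle=-\langle\cL\bw+\mathcal N,Y_j\rangle,\qquad
\langle K,Z_j\rangle=-\langle\mathcal N,Z_j\rangle-\langle\bw,\dot p\cdot\partial_pZ_j\rangle .
\]
Let $E=\ell(\ell+|m_1|+|m_2|+|\dot p|)$. The terms containing $\mathcal N$ or $\partial_pZ_j$ are $O(E)$. Moreover, $|\langle\cL\bw,Y_1\rangle|\lesssim\ell$ and $|\langle\cL\bw,Y_2\rangle|=|\langle Lw_2,\partial_yq^0\rangle|\lesssim|\bw|_\rho$. By \eqref{alg} and \eqref{mat},
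\[
|\dot p|\lesssim E,\qquad|m_1|\lesssim\ell+E,\qquad|m_2|\lesssim|\bw|_\rho+E .
\]
Since $\ell\lesssim\eta$, this gives $E\lesssim\ell^2$, and the result follows.
\end{proof}

\subsection{Virial estimate}
For $A\geqslant2$, let $\zeta_A=\rho^{1/A}$ and $\Phi_A(y)=\int_0^y\zeta_A^2$. Then
\[
e^{-\kappa|y|/A}\leqslant\zeta_A\leqslant2e^{-\kappa|y|/A},\qquad
(\log\zeta_A)''=-\frac{\kappa^2}A\rho^2,\qquad|\Phi_A|\lesssim\min(|y|,A).
\]
Define the Hilbertian norm
\[
D_A(\bw)^2=\|\partial_y(\zeta_Aw_1)\|^2+\|\partial_y(\zeta_Aw_2)\|^2+\|\zeta_Aw_3\|^2+\|\zeta_Aw_4\|^2+|\bw|_\rho^2 .
\]
Since $\rho\leqslant\zeta_A$ and $|\zeta_A'|\leqslant\kappa\zeta_A$, we have
\begin{equation}\label{lD}
\ell+\|\rho\,\partial_yw\|\lesssim D_A(\bw).
\end{equation}

\begin{lemma}\label{lemV}
There are constants $c_1,C_1>0$ such that, if $A\eta\leqslant c_1$, then for all $T>0$,
\[
\int_0^TD_A(\bw)^2\,dt\leqslant C_1A\eta^2+C_1\int_0^T|\bw|_\rho^2\,dt .
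\]
\end{lemma}

\begin{proof}
We drop the index $A$ and write $D=D_A(\bw)$. Consider the localised momentum
\[
I=\int\Phi\,\big(\Im(\overline w\,\partial_yw)+w_3w_4\big),\qquad|I|\lesssim A\eta^2 .
\]
A term $F=(F_1,\dots,F_4)$ in the right-hand side of \eqref{eqw} contributes to $\dot I$ the quantity
\[
\mathcal B(F)=\Im\int(F_1-iF_2)(2\Phi\,\partial_yw+\Phi'w)+\int\Phi\,(F_3w_4+F_4w_3).
\]
Integrating by parts, we obtain
\begin{equation}\label{vir}
\begin{aligned}
\dot I&=2\int\Phi'|\partial_yw|^2-\frac12\int\Phi'''|w|^2+\int\Phi'\Big(\frac{w_3^2+w_4^2}2-\dot\sigma w_3w_4\Big)\\
&\quad+R_1+R_2+\mathcal B(K),
\end{aligned}
\end{equation}
where
\begin{align*}
R_1&=\int\Phi r'|w|^2+\int(2\Phi q'-\Phi'q)w_1w_3,\\
R_2&=-\int\Phi'w_3|w|^2-m_2\Im\int\Phi'\,\overline w\,\partial_yw-\frac{\dot\beta}2\int\Phi|w|^2 .
\end{align*}
Note that the terms $\int\Phi qw_3\partial_yw_1$ coming from the Schr\"odinger part and from the wave part cancel, and so do the terms $\int\Phi w_3\partial_y|w|^2$. The identity is valid in the energy space. Indeed, \eqref{eqw} is a linear system whose coefficients do not depend on $y$, with a source term in $C^0([0,+\infty),L^2_{\rm loc})$. Mollification in $y$ therefore gives \eqref{vir}, integrated in time, for any smooth compactly supported weight. The case of $\Phi_A$ follows by truncation and dominated convergence.

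The first two terms in \eqref{vir} add up to
\[
2\|\partial_y(\zeta w)\|^2+\int(\log\zeta)''\zeta^2|w|^2\geqslant2\|\partial_y(\zeta w)\|^2-\kappa^2|\bw|_\rho^2 .
\]
For $\eta$ small, $|\dot\sigma|\leqslant(1+|\beta_0|)/2$, so the third term is at least $\frac14(1-|\beta_0|)(\|\zeta w_3\|^2+\|\zeta w_4\|^2)$. From $|\Phi|\leqslant|y|$ and \eqref{lD}, we get $|R_1|\lesssim|\bw|_\rho D$. The last two components of $T_1$ vanish, so that $|\mathcal B(T_1)|\lesssim|\bw|_\rho$, while $\mathcal B(T_2)$ and $\mathcal B(\Theta_j)$ are $O(\ell)$. By Lemma~\ref{lemM},
\[
|\mathcal B(K)|\lesssim\ell\,|\bw|_\rho+\ell^3\lesssim|\bw|_\rho D+\eta D^2 .
\]

For the cubic term in $R_2$, we use an argument from \cite{KMM}. Let $g=\zeta w$ and $J=\int\zeta^2|w|^4$. We integrate by parts on each half-line, and discard the boundary terms at $0$, which are non-positive. This gives
\[
J\lesssim\int e^{2\kappa|y|/A}|g|^4\lesssim A\int e^{2\kappa|y|/A}|g|^3|\partial_yg|\lesssim A\|w\|_{L^\infty}J^{1/2}\|\partial_yg\| .
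\]
Hence $J^{1/2}\lesssim A\eta D$. Since $\Im(\zeta^2\overline w\,\partial_yw)=\Im(\overline g\,\partial_yg)$, we deduce
\[
|R_2|\lesssim\|\zeta w_3\|J^{1/2}+|m_2|\,\|w\|\,\|\partial_yg\|+A|\dot\beta|\,\|w\|^2\lesssim A\eta D^2 .
\]
Altogether, for a constant $c>0$,
\[
\dot I\geqslant cD^2-C|\bw|_\rho D-CA\eta D^2 .
\]
For $A\eta$ small, this implies $\dot I\geqslant\frac c2D^2-C|\bw|_\rho^2$. It remains to integrate on $[0,T]$.
\end{proof}

\subsection{An estimate at fixed time frequency}
The following lemma is the only place in this section where Theorem \ref{thmIM} is used. The estimate is uniform in $\lambda$.

\begin{lemma}\label{lemC}
For every $\mu>0$ there exists $A\geqslant2$ with the following property. For all $\lambda\in\R$, all $\theta\in\C^2$, and all $\bff\in H^1(\R;\C)^2\times L^2(\R;\C)^2$ such that $\langle\bff,Y_1\rangle=\langle\bff,Y_2\rangle=0$,
\[
|\bff|_\rho\leqslant\mu D_A(\bff)+A\big\|\rho\,(i\lambda\bff-\cL^0\bff-\theta\cdot T^0)\big\|_{H^{-1}}+A\sum_{j=1,2}|\langle\bff,Z_j^0\rangle|,
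\]
where $\theta\cdot T^0=\theta_1T_1^0+\theta_2T_2^0$.
\end{lemma}

\begin{proof}
Suppose that for some $\mu>0$ the inequality fails for $A=k$, for every integer $k\geqslant2$. We obtain sequences $\lambda_k$, $\theta_k$, $\bff_k$ such that $\langle\bff_k,Y_j\rangle=0$,
\[
|\bff_k|_\rho=1,\qquad D_k(\bff_k)\leqslant\mu^{-1},\qquad\langle\bff_k,Z_j^0\rangle\to0,
\]
and
\begin{equation}\label{res}
\rho\,(i\lambda_k\bff_k-\cL^0\bff_k-\theta_k\cdot T^0)\to0\quad\text{in }H^{-1}.
\end{equation}
The first two components of $\zeta_k\bff_k$ are bounded in $L^2_{\rm loc}$ and their derivatives are bounded in $L^2$. They are thus equicontinuous, and $O(1+|y|^{1/2})$ uniformly in $k$. The last two components are bounded in $L^2$. Along a subsequence, $\zeta_k\bff_k$ converges to a limit $\bff$, locally uniformly for the first two components and weakly in $L^2$ for the last two, and
\[
f_1',\,f_2',\,f_3,\,f_4\in L^2 .
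\]
We have $\rho/\zeta_k\to\rho$ pointwise and $\rho/\zeta_k\leqslant\rho^{1/2}$. By dominated convergence, $|\bff|_\rho=1$. Moreover, $\rho\bff_k\rightharpoonup\rho\bff$ in $L^2$, and so
\begin{equation}\label{orthlim}
\langle\bff,Y_j\rangle=\langle\bff,Z_j^0\rangle=0\qquad(j=1,2).
\end{equation}

Test \eqref{res} against $Y_j/\rho\in H^1$. The term containing $\lambda_k$ vanishes and $\langle\bff_k,(\cL^0)^*Y_j\rangle$ is bounded, so $\theta_k$ is bounded. Next, test \eqref{res} against $\varphi/\rho$, where $\varphi$ is smooth, compactly supported, and such that $\langle\bff,\varphi\rangle\neq0$. This shows that $\lambda_k$ is bounded. Along a further subsequence, $\lambda_k\to\lambda$ and $\theta_k\to\theta$, with
\[
i\lambda\bff-\cL^0\bff=\theta\cdot T^0 .
\]

If $\lambda\neq0$, then by \eqref{alg} and \eqref{liou}, $\bff-(i\lambda)^{-1}\theta\cdot T^0=0$. If $\lambda=0$, then $\cL^0(\bff-\theta\cdot\Theta^0)=0$, and \eqref{liou} gives $\bff-\theta\cdot\Theta^0\in\SPAN_\C(T_1^0,T_2^0)$. Testing against $Z_j^0$ and using \eqref{alg}, \eqref{mat} and \eqref{orthlim}, we find $\theta=0$. In both cases, $\bff\in\SPAN_\C(T_1^0,T_2^0)$. The conditions $\langle\bff,Y_j\rangle=0$ then give $\bff=0$, which contradicts $|\bff|_\rho=1$.
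\end{proof}

\subsection{End of the proof of Theorem \ref{thmAS}}
We freeze the coefficients in \eqref{eqw} and write, with $m=(m_1,m_2)$,
\[
\partial_t\bw=\cL^0\bw+m\cdot T^0+\mathcal E,\qquad
\mathcal E=(\cL-\cL^0)\bw+(K-m\cdot T^0)+\mathcal N .
\]
The operator $\cL-\cL^0$ is of order one, and its coefficients are $O(\eta)$ together with their derivatives. Using also $\|w\|_{L^\infty}\lesssim\eta$, Lemma \ref{lemM} and \eqref{orth}, we obtain
\begin{equation}\label{err}
\|\rho\,\mathcal E\|_{H^{-1}}+\sum_{j=1,2}|\langle\bw,Z_j^0\rangle|\lesssim\eta\,\ell .
\end{equation}

Let $\mu>0$, and let $A$ be given by Lemma \ref{lemC}. For $T\geqslant3$, choose a smooth function $\chi$ supported in $[0,T]$, equal to $1$ on $[1,T-1]$, with $0\leqslant\chi\leqslant1$ and $|\chi'|\leqslant2$. Set
\[
\bff(\lambda)=\int e^{-i\lambda t}\chi(t)\bw(t)\,dt,\qquad\theta(\lambda)=\int e^{-i\lambda t}\chi(t)m(t)\,dt .
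\]
Then $\langle\bff(\lambda),Y_j\rangle=0$ and
\[
i\lambda\bff-\cL^0\bff-\theta\cdot T^0=\int e^{-i\lambda t}(\chi'\bw+\chi\mathcal E)\,dt .
\]
We apply Lemma \ref{lemC} for each $\lambda$, take squares and integrate in $\lambda$. All the norms involved are Hilbertian and independent of time, so Plancherel's theorem applies. With \eqref{err} and \eqref{lD}, and using \eqref{small} on the two intervals where $\chi\neq1$, we get, for a constant $C_2$,
\[
\int_0^T|\bw|_\rho^2\,dt\leqslant C_2(\mu^2+A^2\eta^2)\int_0^TD_A(\bw)^2\,dt+C_2A^2\eta^2 .
\]
We now fix $\mu$ such that $C_1C_2\mu^2\leqslant\frac14$, which determines $A$. We then take $\eta$ so small that $A\eta\leqslant c_1$ and $C_1C_2A^2\eta^2\leqslant\frac14$. Combining the last estimate with Lemma \ref{lemV} and \eqref{lD}, and letting $T\to+\infty$, we obtain
\begin{equation}\label{final}
\int_0^{+\infty}\big(\|\rho\,\partial_yw\|^2+\|\rho\bw\|^2\big)\,dt\lesssim A^2\eta^2 .
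\end{equation}

By Lemma \ref{lemM} and \eqref{final}, $\dot p$ is integrable. Hence $p(t)$ has a limit $(\omega_+,\beta_+)$, which is within $C\eta$ of $p_0$. Next, we multiply \eqref{eqw} by $\rho^2\bw$ and integrate by parts, using mollification as above. The terms $iw$ with real coefficients do not contribute, and Lemma \ref{lemM} gives
\[
\Big|\frac d{dt}\ell^2\Big|\lesssim\ell^2+\ell\,\|\rho\,\partial_yw\| .
\]
By \eqref{final}, both $\ell^2$ and its derivative are integrable, so $\ell(t)\to0$ as $t\to+\infty$. Thus $w_3,w_4\to0$ in $L^2_{\rm loc}$. Moreover, $w\to0$ locally uniformly, since
\[
\|\rho^{1/2}w\|_{L^\infty}^2\lesssim\|\rho w\|\,\|w\|_{H^1}\lesssim\eta\,\ell .
\]
In view of \eqref{dec}, this is the convergence stated in Theorem \ref{thmAS}. Finally, $m(t)\to0$ by Lemma \ref{lemM}, which gives $\dot\sigma\to\beta_+$ and $\dot\gamma\to\omega_++\beta_+^2/4$. Given $\alpha$, it remains to take $\eta$ small enough, and to choose $\delta$ by \eqref{orb}. \qed

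\section*{Appendix}

We deduce Theorem \ref{thmPer} from Theorem \ref{thmIM}. The vectors $(a_1Q',a_2Q,0,0)$ clearly solve \eqref{LinZ}. Conversely, let $\mathbf U=(U_1,U_2,N,V)$ be a $T$-periodic solution in $C^0(\R,H^1(\R)^2\times L^2(\R)^2)$. By \eqref{LinZ}, $\mathbf U$ is $C^1$ with values in $H^{-1}(\R)^4$. For $k\in\Z$, set
\[
\lambda_k=\frac{2\pi k}T,\qquad\bff_k=\frac1T\int_0^Te^{-i\lambda_ks}\,\mathbf U(s)\,ds\in H^1(\R;\C)^2\times L^2(\R;\C)^2 .
\]
An integration by parts in $s$ shows that $\bff_k$ solves \eqref{IM} with $\lambda=\lambda_k$. By Theorem~\ref{thmIM}, $\bff_k=0$ for $k\neq0$, and $\bff_0=(a_1Q',a_2Q,0,0)$, where $a_1$ and $a_2$ are real because $\mathbf U$ is real. A continuous periodic function with values in a Hilbert space is determined by its Fourier coefficients. Hence $\mathbf U(s)=\bff_0$ for all $s$. \qed

\end{document}
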